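\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\hX}{\widehat X}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Translates of positive entropy measures]{Measure rigidity for translates of positive entropy measures in the space of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ be prime and let $S$ be the diagonal flow on $\SL_n(\R)/\SL_n(\Z)$ that governs simultaneous Diophantine approximation. We move an $S$ ergodic measure of positive entropy by an arbitrary divergent sequence of elements of the centralizer of $S$, or of branches of Hecke correspondences. We prove that if no mass escapes, then the images converge to Haar measure. No second invariance, recurrence or averaging is required. As a consequence, the vectors that are uniformly badly approximable for any given unbounded family of norms and multipliers form a set of Hausdorff dimension zero. This strengthens the theorem of Einsiedler, Katok and Lindenstrauss on Littlewood's conjecture, and gives its analogue for the mixed Littlewood conjecture for every sequence.
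\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$ and put $d=n-1$. We write $G=\SL_n(\R)$ and $\Gamma=\SL_n(\Z)$. We ident the space $X=G/\Gamma$ with the space of unimodular lattices in $\R^n$ and denote its Haar probability measure by $m_X$. For $t\in\R$, $\xi\in\R^d$ and $A\in\SL_d(\R)$ let
\[
a_t=\begin{pmatrix}2^{t/n}I&0\\0&2^{-dt/n}\end{pmatrix},\qquad
u(\xi)=\begin{pmatrix}I&\xi\\0&1\end{pmatrix},\qquad
b_A=\begin{pmatrix}A&0\\0&1\end{pmatrix}.
\]
The flow $S=\{a_t\}$ has many ergodic measures, and we are concerned with the extra information that singles out $m_X$.

The known rigidity theorems ask for a second symmetry. Shi and Weiss \cite{sw} for $n=3$, and Einsiedler and Shi \cite{es} for all $n$, classified the measures that are also invariant under a unipotent group normalized by $S$. Einsiedler, Katok and Lindenstrauss \cite{ekl} classified the ergodic measures of positive entropy for the whole diagonal group when $n\ge3$. For prime $n$ they found only $m_X$. For $n=2$, Lindenstrauss \cite{l06} used recurrence under a Hecke correspondence. These theorems are typically applied to a given measure after averaging it over a group, as in \cite{ekl,ek07,shi}. That procedure gives no information about a sparse set of translates.

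We show that the second symmetry can be dropped. A sequence of probability measures on $X$ is \emph{tight} if for each $\delta>0$ some compact set has measure greater than $1-\delta$ for all of them.

\begin{thm}\label{thm;real}
Let $n$ be prime and let $\mu$ be an $S$ invariant and ergodic probability measure on $X$ with positive entropy. Let $A_k\to\infty$ in $\SL_d(\R)$. If the sequence $b_{A_k}\mu$ is tight, then it converges to $m_X$.
\end{thm}

To include Hecke correspondences, let
\[
\hX=\varprojlim G/\Gamma(N)=(G\times\SL_n(\widehat\Z))/\Gamma
\]
be the inverse limit of the principal congruence covers, with projection $\pr:\hX\to X$. Let $\mathcal D$ be the discrete set of finite index subgroups of $\Z^n$ that are not contained in $N\Z^n$ for any $N>1$. Each $\Delta\in\mathcal D$ defines a proper $G$ equivariant map
\[
\pi_\Delta:\hX\to X,\qquad g\Gamma(N)\mapsto[\Z^n:\Delta]^{-1/n}g\Delta\quad(N\Z^n\subset\Delta).
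\]
Our main result is the following. It contains Theorem \ref{thm;real}, since an ergodic measure on $X$ lifts to an ergodic measure on $\hX$.

\begin{thm}\label{thm;main}
Let $n$ be prime and let $\mu$ be an $S$ invariant and ergodic probability measure on $\hX$ whose projection to $X$ has positive entropy. Let $(A_k,\Delta_k)\to\infty$ in $\SL_d(\R)\times\mathcal D$, and put $\nu_k=b_{A_k}(\pi_{\Delta_k})_*\mu$. If the sequence $\nu_k$ is tight, then it converges to $m_X$. For $n=2$ it is always tight.
\end{thm}

\begin{cor}\label{cor;dioph}
Let $d+1$ be prime and let $(A_k,h_k)$ be an unbounded sequence in $\SL_d(\R)\times\N$. For every $\xi\in\R^d$ outside a set of Hausdorff dimension zero,
\begin{equation}\label{eq;dioph}
\inf_k\ \liminf_{q\to\infty}\ q^{1/d}\min_{p\in\Z^d}\|A_k(qh_k\xi-p)\|=0 .
\end{equation}
\end{cor}

We spell out two cases, writing $\langle x\rangle$ for the distance from $x$ to $\Z$. For $d=2$ and any unbounded set $\mathcal R\subset[1,\infty)$, we get
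\[
\inf_{r\in\mathcal R}\ \liminf_{q\to\infty}\ q\max\big(r\langle q\xi_1\rangle,r^{-1}\langle q\xi_2\rangle\big)^2=0
\]
outside a set of dimension zero. This implies the theorem of \cite{ekl} on the exceptions to Littlewood's conjecture. It also shows that the shapes of the approximating boxes can be prescribed as sparsely as we like.

For $d=1$ and any infinite set $H\subset\N$, we get $\inf_{h\in H}\liminf_q q\langle qh\xi\rangle=0$ outside a set of dimension zero. Suppose that $H$ is totally ordered by divisibility and contains $1$, and put $|q|_H=\min\{1/h:h\in H,\ h\mid q\}$. Then the mixed Littlewood conjecture $\liminf_q q|q|_H\langle q\xi\rangle=0$ of de Mathan and Teuli\'e \cite{dmt} holds outside a set of dimension zero. Einsiedler and Kleinbock \cite{ek07} proved this for the powers of a prime, where a group action is available. For general $H$ it is new as far as we know.

The next corollary applies in particular to every connected diagonal group of rank at least two that contains $S$, maximal or not.

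\begin{cor}\label{cor;inv}
Let $n$ be prime and let $A\in\SL_d(\R)$ generate an unbounded group. Then $m_X$ is the only probability measure on $X$ that is invariant and ergodic under $\langle S,b_A\rangle$ and has positive entropy for $S$.
\end{cor}

Primality is needed. Suppose $n=rm$ with $r,m\ge2$. A totally real field of degree $r$ gives a proper closed orbit of finite volume of the group $\{(g_i)\in\GL_m^+(\R)^r:\prod\det g_i=1\}$, which contains $S$. The $S$ ergodic components of its measure have positive entropy and are invariant under the first factor $\SL_m(\R)$, which consists of matrices $b_A$. We do not know whether tightness is automatic for odd primes $n$.

The proof starts from the limit $\eta_w$ of the $k$th image of a point $w$, taken in the sense of random measures over $(\hX,\mu)$. The main new step is Proposition \ref{prop;sep}: two different images of the same point are exponentially unlikely to follow each other for a long time, uniformly in the two indices. Hence the family $\eta_w$ has positive entropy relative to $\mu$. We then take two $\eta_w$ typical points on one stable leaf and move $w$ along its unstable leaf. This produces invariance under a unipotent element, and the theorem of \cite{es} identifies the limit.

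This drift argument goes back to Ratner \cite{r83}. Our version borrows from the high and low entropy methods \cite{ek03,l06}, from Benoist and Quint \cite{bq}, and from Eskin and Mirzakhani \cite{em}. Proposition \ref{prop;sep} takes the place of the exclusion of exceptional returns in \cite{ekl}, and of recurrence off the diagonal in \cite{bq}.

\section{Conditional measures on unstable leaves}

Until the end of Section \ref{sec;rigidity}, $n$ is prime and $\mu$ is as in Theorem \ref{thm;main}. We put $a=a_1$ and $U=u(\R^d)$, and we let $M$ be the centralizer of $S$ in $G$. Thus $M$ consists of block diagonal matrices.

Let $\mu_w$ be the leafwise measures of $\mu$ along $U$; see \cite[\S\S6--7]{el}. They are Radon measures on $\R^d$, defined up to scalars, whose restrictions give the conditional measures of $\mu$ on pieces of $U$ orbits. We recall that:
\begin{itemize}
\item $\mu_{a_tw}$ is the image of $\mu_w$ under dilation by $2^t$;
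\item on a conull set, $\mu_{u(\xi)w}$ is the translate of $\mu_w$ by $-\xi$;
\item a $\mu$ null set meets almost every orbit in a $\mu_w$ null set.
\end{itemize}

\begin{lem}\label{lem;E}
There is a nonzero subspace $E\subset\R^d$ such that almost every $\mu_w$ is supported on $E$ and gives no mass to proper algebraic subsets of $E$.
\end{lem}

\begin{proof}
Average $\mu$ over the action of $\SL_n(\widehat\Z)$, which commutes with $G$. The result is locally the product of $\pr_*\mu$ with Haar measure, so it has the same leafwise measures as $\pr_*\mu$. These are not point masses, because the entropy is positive \cite[Theorem 7.6]{el}. The ergodic components of the average are the $\SL_n(\widehat\Z)$ translates of $\mu$. By the Hopf argument, passing to ergodic components does not change leafwise measures along $U$. So $\mu_w$ is almost surely not a point mass.

Let $r$ be the least integer such that, with positive probability, $\mu_w$ charges a real algebraic set of dimension $r$. By minimality, $\mu_w$ almost every point of such a set is a smooth point of it, and it is also a density point. Put
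\[
\psi(w)=\inf_{\dim E'=r}\ \frac1{\mu_w(\{\|\xi\|<1\})}\int_{\|\xi\|<1}\operatorname{dist}(\xi,E')\dd\mu_w(\xi).
\]
Taking tangent spaces, we see that $\psi(a_tw)\to0$ as $t\to\infty$ on a set of positive measure. By ergodicity $\psi=0$ almost everywhere.

It follows that the support of $\mu_w$ in each ball about $0$ spans a space of dimension at most $r$, and hence exactly $r$. So the whole support spans an $r$ dimensional space. This space is an $S$ invariant function of $w$, and is therefore a constant $E$. The first paragraph gives $r>0$, and the minimality of $r$ gives the last assertion.
\end{proof}

We now place a random dyadic grid on each orbit of $u(E)$, as in the theory of fractal distributions \cite{f08,h10}. Identify $E$ isometrically with $\R^r$, and let
\[
\Sigma=(\R^r\times\Z_2^r)/\Z^r=[0,1)^r\times\Z_2^r
\]
be the dyadic solenoid. Let $\Omega=\hX\times\Sigma$, and let $\PP$ be the product of $\mu$ with Haar measure. For $\omega=(w,\sigma)$ and $\zeta\in E$ put
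\[
T\omega=(aw,2\sigma),\qquad \zeta\cdot\omega=(u(\zeta)w,\sigma+\zeta).
\]
The map $T$ is invertible and preserves $\PP$.

Let $\xi_j=\xi_j(\omega)\in[0,1)^r$ be the real coordinate of $2^j\sigma$. Let $\cA_j$ be the $\sigma$-algebra generated by $\omega\mapsto(-\xi_j)\cdot T^j\omega$. Its atoms are cubes of side $2^{-j}$ in $E$ orbits. The $\sigma$-algebra $\cA_{j+L}$ is generated by $\cA_j$ and the first $L$ binary digits of $\xi_j$.

Let $\theta_\omega$ be the conditional law of $\xi_0$ given $\cA_0$. Since Haar measure on $\Sigma$ is translation invariant, the leafwise measures of $\PP$ along $E$ are the $\mu_w$. So $\theta_\omega$ is the normalized restriction to $[0,1)^r$ of a translate of $\mu_w$.

By a \emph{quadratic map} we mean a polynomial map of degree at most $2$ from $E$ to a space of matrices or vectors. Its norm $\|P\|$ is the supremum over $[0,1]^r$ of the largest entry $|P|$.

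\begin{lem}\label{lem;poly}
For every $\delta>0$ there are $\rho,\alpha,C>0$ and a set $\Omega_1\in\cA_0$ with $\PP(\Omega_1)>1-\delta$ such that the following hold.
\begin{enumerate}
\item If $\omega\in\Omega_1$ and $P\ne0$ is a quadratic map, then $\theta_\omega(|P|\le\rho\|P\|)\le1/4$.
\item Let $P$ be a nonzero quadratic map depending $\cA_j$ measurably on $\omega$, and let $K\ge1$. With probability at most $C2^{-\alpha K}$, we have both $|P(\xi_j)|\le8^{-K}\|P\|$ and $T^i\omega\in\Omega_1$ for at least half of the integers $i\in[j,j+K)$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to treat scalar $P$. By Lemma \ref{lem;E} and compactness of $\{\|P\|=1\}$, the quantity $\sup_P\theta_\omega(|P|\le\rho\|P\|)$ tends to $0$ with $\rho$ almost surely. This proves (1).

For (2) we may take $j=0$. Choose $L$ so that every quadratic $Q$ varies by at most $\rho\|Q\|/2$ on subcubes of side $2^{-L}$. Let $P_i$ be the restriction of $P$ to the dyadic cube of side $2^{-i}$ containing $\xi_0$, rescaled to the unit cube. Then $P_i$ is $\cA_i$ measurable, $P_i(\xi_i)=P(\xi_0)$, and $\|P_i\|\gg4^{-i}\|P\|$.

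Let $D_i\in\cA_{i+L}$ be the event that $|P_i|\le\rho\|P_i\|/2$ somewhere on the dyadic cube of side $2^{-L}$ containing $\xi_i$. For large $K$, the event in (2) implies $D_i$ for all $0\le i<K$. Put $\chi_i=1_{\Omega_1}\circ T^i$. By (1), the conditional expectation of $4^{\chi_i}1_{D_i}$ given $\cA_i$ is at most $1$. So the product of these variables over the $i\in[0,K)$ in one residue class modulo $L$ has expectation at most $1$. On the event in (2), one of these $L$ products is at least $4^{K/2L}$. The event therefore has probability at most $L2^{-K/L}$.
\end{proof}

Given a lattice $x$, a subspace is \emph{rational} if it is spanned by vectors of $x$. The first part of the next lemma is the argument of \cite[Lemma 3.2]{es}.

\begin{lem}\label{lem;scalar}
If $x\in X$ is recurrent under $S$ in both directions, then it has no proper nonzero $S$ invariant rational subspace. For $\pr_*\mu$ almost every $x$, every linear map that commutes with $S$ and preserves $\Q x$ is scalar.
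\end{lem}

\begin{proof}
The determinant of $a_t$ on an invariant subspace of dimension $0<k<n$ is $2^{kt/n}$ or $2^{(k-n)t/n}$. If the subspace is rational, its covolume tends to $0$ in one direction, and the orbit diverges.

Now let $x$ be recurrent and let $\gamma$ be a map as in the statement. The kernel of a rational polynomial in $\gamma$ is rational and $S$ invariant. So $\Q[\gamma]$ is a field. Its degree divides $n$, and is therefore $1$ or $n$.

Suppose the degree is $n$, and write $x=g\Z^n$. Then $g^{-1}ag$ commutes with the rational matrix $g^{-1}\gamma g$, which has distinct eigenvalues. For each such matrix this leaves finitely many choices of $g^{-1}ag$. So $x$ lies in a fixed countable union of $M$ orbits. This union meets each $U$ orbit in a countable set, so it is null by Lemma \ref{lem;E}.
\end{proof}

\section{Separation of the translates}

Choose $t_k\in\R$ so that the linear map $B_k=2^{t_k}A_k|_E:E\to\R^d$ has operator norm $1$. For $\omega=(w,\sigma)$ put $\pi_k(\omega)=a_{t_k}b_{A_k}\pi_{\Delta_k}(w)$. Since $\mu$ is $S$ invariant, the law of $\pi_k$ is $\nu_k$. Moreover,
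\begin{equation}\label{eq;equiv}
\pi_k(T\omega)=a\pi_k(\omega),\qquad \pi_k(\zeta\cdot\omega)=u(B_k\zeta)\pi_k(\omega).
\end{equation}
In particular $u(-B_k\xi_j)\pi_k(T^j\omega)$ is $\cA_j$ measurable.

We write elements of $G$ in blocks of sizes $d$ and $1$:
\[
g=\begin{pmatrix}D&p\\c&e\end{pmatrix},\qquad
g_j:=a^jga^{-j}=\begin{pmatrix}D&2^jp\\2^{-j}c&e\end{pmatrix}.
\]
Let $\cB(s_-,s_0,s_+)$ be the set of $g\in G$ with
\[
\|c\|<s_-,\qquad \|D-I\|<s_0,\qquad |e-1|<s_0,\qquad \|p\|<s_+ .
\]
The sets $\cB_J=\cB(\frac14,\frac14,2^{-J})$ are Bowen balls for $a$. The aim of this section is the following estimate.

\begin{prop}\label{prop;sep}
Suppose the sequence $\nu_k$ is tight. For every $\delta>0$ there are $C,\alpha>0$ and sets $\Omega(k)$ with $\PP(\Omega(k))>1-\delta$ such that, for each $k$, for all $l$ sufficiently large in terms of $k$, and for all $J\ge0$,
\[
\PP\{\omega\in\Omega(k):\pi_l(\omega)\in\cB_J\pi_k(\omega)\}\le C2^{-\alpha J}.
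\]
\end{prop}

We need a quantitative form of the fact that an integer matrix of prime size with a repeated eigenvalue is reducible over $\Q$. Let $e_n$ be the last standard basis vector.

\begin{lem}\label{lem;liouville}
There is $0<\epsilon<1/(100n)$, depending only on $n$, with the following property. Let $Y\subset X$ be compact and let $\ell$ be large in terms of $Y$. Let $y\in Y$ be fixed by a nonscalar $\gamma\in G$ with $\|\gamma\|\le2^{3n\epsilon\ell}$. Suppose that for some $\lambda\in\R$ and some unit vector $v\perp e_n$,
\[
\|\gamma v-\lambda v\|\le2^{-\ell/4},\qquad \|\gamma e_n-\lambda e_n\|\le2^{-\ell/4}.
\]
Then $a^iy\notin Y$ for $\ell/16n\le i\le\ell/8n$.
\end{lem}

\begin{proof}
The constants in $O(\epsilon\ell)$ depend only on $n$. In a basis of $y$ of bounded size, $\gamma$ is an integer matrix. It lies within $2\cdot2^{-\ell/4}$ of a matrix that has a two dimensional eigenspace, and hence a minimal polynomial of degree less than $n$. So the integer vector $I\wedge\gamma\wedge\dots\wedge\gamma^{n-1}$ has norm at most $2^{O(\epsilon\ell)-\ell/4}$, and it vanishes if $\epsilon$ is small. Thus the minimal polynomial $\chi$ of $\gamma$ has degree less than $n$.

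The monic irreducible factors of $\chi$ have integer coefficients of size $2^{O(\epsilon\ell)}$. From $\chi(\gamma)e_n=0$ we get $|\chi(\lambda)|\le2^{O(\epsilon\ell)-\ell/4}$. So one of these factors satisfies $|\chi_1(\lambda)|\le2^{O(\epsilon\ell)-\ell/4n}$, and the same bound holds for $\|\chi_1(\gamma)e_n\|$.

If $\chi_1(\gamma)=0$, then $\Q[\gamma]$ is a field whose degree is a proper divisor of $n$, and $\gamma$ is scalar. So $\chi_1(\gamma)\ne0$. A nonzero row of this integer matrix is a vector $\phi$ of the dual lattice of $y$ with
\[
\|\phi\|\le2^{O(\epsilon\ell)},\qquad|\phi(e_n)|\le2^{-\ell/5n}.
\]
For $i$ in the stated range,
\[
\|\phi\circ a^{-i}\|\le2^{O(\epsilon\ell)-\ell/16n^2}+2^{\ell/8n-\ell/5n}.
\]
For small $\epsilon$ this tends to $0$ as $\ell\to\infty$. Mahler's criterion finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop;sep}]
Put $y_j=\pi_k(T^j\omega)$ and $y'_j=\pi_l(T^j\omega)$. Choose a compact set $Y$ and a set $\Omega_1$ as in Lemma \ref{lem;poly}, with $\inf_k\nu_k(Y)$ and $\PP(\Omega_1)$ close to $1$. Call $j\in\Z$ \emph{good} if $y_j\in Y$ and $T^j\omega\in\Omega_1$. Let $\Omega(k)$ be the set of $\omega$ such that, for every $\ell\ge1$,
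\begin{equation}\label{eq;good}
\text{at most $\epsilon\ell/50$ integers in $[-2\ell,2\ell]$ are not good.}
\end{equation}
By the maximal ergodic inequality we can arrange that $\PP(\Omega(k))>1-\delta$ for all $k$. Suppose now that $\omega\in\Omega(k)$ and $y'_0=gy_0$ with $g\in\cB_J$. Then $y'_j=g_jy_j$ for all $j$. We may assume that $J$ is large.

\emph{Step 1: the two orbits separate in both directions.} Suppose $p=0$ or $c=0$. Then $g_j$ tends to $h=\operatorname{diag}(D,e)\in M$ in one direction. By Poincar\'e recurrence of the pair $(y_0,y_0')$, almost surely $y'_0=hy_0$. So a scalar multiple of $(a_{t_l}b_{A_l})^{-1}h\,a_{t_k}b_{A_k}$ maps the sublattice of $\pr(w)$ given by $\Delta_k$ onto the one given by $\Delta_l$. By Lemma \ref{lem;scalar} this map is almost surely scalar.

Hence $\Delta_k=\Delta_l$ and $h=\pm a_{t_l-t_k}b_{A_lA_k^{-1}}$, so that $A_lA_k^{-1}$ lies in a fixed compact set. This is impossible for large $l$. We may therefore assume $p\neq0$ and $c\ne0$.

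Let $j_-$ be the least integer with $2^{-j_-}\|c\|\le1$, and let $j_+$ be the greatest integer with $2^{j_+}\|p\|\le1$. Put $\ell=j_+-j_-$. Then $\ell\ge J$ and $-\ell\le j_-\le0$.

\emph{Step 2: polynomials known at time $j$.} For $h=\left(\begin{smallmatrix}D'&p'\\c'&e'\end{smallmatrix}\right)\in G$ and $\zeta\in E$ put
\[
h[\zeta]=u(B_l\zeta)\,h\,u(-B_k\zeta)=\begin{pmatrix}D_h(\zeta)&N_h(\zeta)\\c'&e'-c'B_k\zeta\end{pmatrix},
\]
where
\[
D_h(\zeta)=D'+(B_l\zeta)c',\qquad N_h(\zeta)=p'+(e'B_l-D'B_k)\zeta-(c'B_k\zeta)B_l\zeta .
\]
Since $\|B_k\|=\|B_l\|=1$, we have
\begin{equation}\label{eq;norms}
\|D_h\|\gg\|c'\|,\qquad\|N_h\|\asymp\|p'\|+\|e'B_l-D'B_k\|+\|c'B_k\|.
\end{equation}
Here and below implied constants depend only on $n$. Replacing $h$ by $h[\pm\xi_j]$ changes $\|h\|$, $\|D_h\|$ and $\|N_h\|$ by bounded factors.

The points $z_j=u(-B_k\xi_j)y_j$ and $z_j'=u(-B_l\xi_j)y_j'$ are $\cA_j$ measurable. So is the set
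\[
\mathcal H_j=\{h\in G:hz_j=z'_j\}.
\]
It contains $h_j:=g_j[-\xi_j]$, and
\[
D_{h_j}(\xi_j)=D,\qquad N_{h_j}(\xi_j)=2^jp .
\]
Fix a large constant $C_1=C_1(n)$. Let $\mathcal P_{j,\ell}$ consist of the nonzero maps among the following:
\begin{enumerate}
\item the maps $N_h$ with $h\in\mathcal H_j$ and $\|h\|\le C_1$, provided that $z_j\in u(\beta)Y$ for some $\|\beta\|\le\sqrt d$;
\item the maps $D_h$ with $h$ in
\[
\mathcal C_{j,\ell}=\{h\in\mathcal H_j:\|h\|\le C_12^{2\epsilon\ell},\ \|N_h\|\le2^{-\ell/3}\},
\]
provided that this set has at most two elements.
\end{enumerate}
The set $\mathcal P_{j,\ell}$ is $\cA_j$ measurable, and its cardinality is bounded in terms of $Y$. We claim that
\begin{equation}\label{eq;claim}
|P(\xi_j)|\ll2^{-\epsilon\ell}\|P\|\quad\text{for some $j$ with $|j-j_-|\le2\epsilon\ell$ and some $P\in\mathcal P_{j,\ell}$.}
\end{equation}

\emph{Step 3: proof of the claim.} Put $\Theta=\|eB_l-DB_k\|+2^{-j_-}\|cB_k\|$.

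Suppose first that $\Theta\ge2^{-\ell/2}$. By \eqref{eq;good} there is a good $j\in[j_-,j_-+\epsilon\ell]$. Then $\|h_j\|\le C_1$. By \eqref{eq;norms} we have $\|N_{h_j}\|\gg2^{-\epsilon\ell-\ell/2}$, whereas $|N_{h_j}(\xi_j)|\le2^{\epsilon\ell-\ell}$. So \eqref{eq;claim} holds with $P=N_{h_j}$.

Suppose next that $\Theta<2^{-\ell/2}$. Choose a good $j\in[j_--2\epsilon\ell,j_--\epsilon\ell]$. Then
\[
2^{\epsilon\ell-1}\le2^{-j}\|c\|\le2^{2\epsilon\ell},\qquad \|N_{h_j}\|\ll2^{2\epsilon\ell-\ell/2}.
\]
So $h_j\in\mathcal C_{j,\ell}$. Also $\|D_{h_j}\|\gg2^{\epsilon\ell}$, while $D_{h_j}(\xi_j)$ is bounded. The claim follows once we show that $\mathcal C_{j,\ell}\subset\{\pm h_j\}$.

Let $h\in\mathcal C_{j,\ell}$ and put $g'=h[\xi_j]$, so that $g'y_j=y'_j$. Choose a unit vector $\zeta\in E$ with $\|B_k\zeta\|=1$, and put $v=(B_k\zeta,0)$ and $v'=(B_l\zeta,0)$. Let $e'$ be the lower right entry of $g'$. By \eqref{eq;norms},
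\[
g'v=e'v'+O(2^{-\ell/3}),\qquad g'e_n=e'e_n+O(2^{-\ell/3}).
\]
The same holds for $g_j$ with $e$ in place of $e'$, and $|e-1|<1/4$.

The element $\gamma=g_j^{-1}g'$ fixes $y_j\in Y$. Since $\|g_j^{-1}\|\ll2^{2d\epsilon\ell}$, it satisfies the inequalities of Lemma \ref{lem;liouville} with $\lambda=e'/e$. If it were not scalar, no integer in $[j+\ell/16n,j+\ell/8n]$ would be good, contrary to \eqref{eq;good}. So $\gamma=\pm I$ and $h=\pm h_j$. This proves \eqref{eq;claim}.

\emph{Step 4: summation.} Put $K=\lfloor\epsilon\ell/4\rfloor$. For large $\ell$, \eqref{eq;claim} gives $|P(\xi_j)|\le8^{-K}\|P\|$. By \eqref{eq;good}, at least half of the integers in $[j,j+K)$ are good. We apply Lemma \ref{lem;poly}(2) to each fixed pair $(j,\ell)$ and each member of $\mathcal P_{j,\ell}$. The probability in the proposition is then at most a constant times
\[
\sum_{\ell\ge J}\ \sum_{|j|\le2\ell}2^{-\alpha\epsilon\ell/4}.
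\]
This decays exponentially in $J$, and no constant depends on $k$ or $l$.
\end{proof}

A simpler form of the same argument gives the last assertion of Theorem \ref{thm;main}.

\begin{lem}\label{lem;tight}
If $n=2$, the sequence $\nu_k$ is tight.
\end{lem}

\begin{proof}
Here $E=\R$ and $B_k=1$. Choosing $\Omega_1$ of large measure and discarding a set of small measure independent of $k$, we may assume the following: for every $\ell\ge1$, at most $\ell/100$ integers $i\in[-\ell,0)$ have $T^i\omega\notin\Omega_1$.

Suppose $\pi_k(\omega)$ contains a primitive vector $v=(v_1,v_2)$ of norm less than $2^{-J}$. By recurrence, $v_2\ne0$ almost surely. Choose an integer $\ell\ge2J$ with $1\le2^{\ell/2}|v_2|\le2$. The vector $\hat v=u(-\xi_{-\ell})a^{-\ell}v$ is primitive in an $\cA_{-\ell}$ measurable lattice and has norm at most $5$. The number of such vectors in a unimodular planar lattice is bounded by an absolute constant.

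The polynomial $P(\zeta)=\hat v_1+\zeta\hat v_2$ satisfies $\|P\|\ge1/2$ and $|P(\xi_{-\ell})|\le2^{-\ell/2}$. Apply Lemma \ref{lem;poly}(2) with $K=\lfloor\ell/8\rfloor$ and sum over $\ell\ge2J$. The resulting bound tends to $0$ as $J\to\infty$, uniformly in $k$.
\end{proof}

\section{Measure rigidity}\label{sec;rigidity}

In this section we prove Theorem \ref{thm;main}. We use the following case of the theorem of Einsiedler and Shi \cite[Theorem 1.1]{es}.

\begin{thm}\label{thm;es}
Let $F$ be a nontrivial one parameter unipotent subgroup of $G$ normalized by $S$. Every $SF$ invariant and ergodic probability measure on $X$ is the $L$ invariant probability measure on a closed orbit of a closed subgroup $L\supset SF$.
\end{thm}

Let $\mathcal U$ be the set of unipotent elements of $U\cup M$ other than $I$.

\begin{lem}\label{lem;unique}
Let $\gamma\in\mathcal U$. Then $m_X$ is the only probability measure on $X$ invariant under both $a$ and $\gamma$.
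\end{lem}

\begin{proof}
Let $F$ be the one parameter unipotent group through $\gamma$. It is normalized by $S$. Let $Lx$ be an orbit as in Theorem \ref{thm;es}, with $x$ recurrent. Let $\mathbf L$ be the identity component of the Zariski closure of the stabilizer of $x$ in $L$. It is defined over $\Q$ for the rational structure $\Q x$, and it contains $SF$ by the Borel density theorem \cite{dani}.

By Lemma \ref{lem;scalar}, $\mathbf L$ acts irreducibly on $\Q x$. So its irreducible constituents over $\overline\Q$ are Galois conjugate, and their common dimension divides $n$. This dimension is not $1$, because a group containing $F$ is not diagonalizable. Hence $\mathbf L$ is absolutely irreducible.

The Lie algebra $\mathfrak l$ of $\mathbf L(\R)$ is the sum of its upper right, block diagonal and lower left parts. If the upper right part is $E'\subset\R^d$, then $E'\oplus\R e_n$ is $\mathfrak l$ invariant, so $E'=\R^d$. By duality the lower left part is also full, and $\mathfrak l=\mathfrak{sl}_n(\R)$. The Lie algebra of $L$ is nonzero and normalized by $\mathbf L$, so $L=G$. Thus $m_X$ is the only $SF$ invariant probability measure.

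The closure of $\langle a,\gamma\rangle$ is normal and cocompact in $SF$. (If $\gamma\in U$, it contains $F$.) So the average over the compact quotient of a measure as in the lemma is $m_X$. All the measures being averaged are $a$ invariant, and $m_X$ is $a$ ergodic. Hence they all equal $m_X$.
\end{proof}

Assume from now on that $\nu_k$ is tight. It suffices to show that every limit point $\nu$ is $m_X$. Passing to a subsequence, we assume that $\nu_k\to\nu$, that $B_k\to B$, and that the law of $(\omega,\pi_k(\omega))$ converges to a probability measure
\[
\tau=\int\delta_\omega\times\eta_\omega\dd\PP(\omega)\quad\text{on }Z=\Omega\times X.
\]
Then $\|B\|=1$, and $\tau$ projects to $\nu$. The measure $\tau$ is invariant under $T(\omega,y)=(T\omega,ay)$.

Since the first marginal is fixed, Lusin's theorem extends the convergence to bounded test functions that are measurable in $\omega$ and continuous in $y$. The same is true for sequences of measures whose first marginals are dominated by $\PP$. For nonnegative functions that are lower semicontinuous in $y$, the integral against the limit is at most the lower limit of the integrals.

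\begin{lem}\label{lem;limit}
The map $\omega\mapsto u(-B\xi_0)\eta_\omega$ is $\cA_0$ measurable modulo null sets. For $\tau$ almost every $z=(\omega,y)$,
\[
h(z):=\liminf_{J\to\infty}-\frac1J\log\eta_\omega(\cB_Jy)>0 .
\]
\end{lem}

\begin{proof}
Let $\varphi\in C_c(X)$. The functions $\varphi(u(-B_k\xi_0)\pi_k(\omega))$ are $\cA_0$ measurable, and they converge weakly in $L^2(\PP)$ to $\int\varphi(u(-B\xi_0)y)\dd\eta_\omega(y)$. This gives the first assertion.

Letting $l\to\infty$ in Proposition \ref{prop;sep}, we get
\[
\int_{\Omega(k)}\eta_\omega(\cB_J\pi_k(\omega))\dd\PP(\omega)\le C2^{-\alpha J}.
\]
Let $\tau'$ be a limit point of the images of $\PP|_{\Omega(k)}$ in $Z$. Then $\tau'\le\tau$ and $\tau'(Z)\ge1-\delta$. The function $y\mapsto\eta_\omega(\cB_Jy)$ is lower semicontinuous, so $\int\eta_\omega(\cB_Jy)\dd\tau'\le C2^{-\alpha J}$. By the Borel--Cantelli lemma, $h>0$ almost everywhere for $\tau'$. Finally, $\delta$ is arbitrary.
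\end{proof}

For a row vector $c$ put $v(c)=\left(\begin{smallmatrix}I&0\\c&1\end{smallmatrix}\right)$. The next lemma is a relative form of the familiar fact that positive entropy is visible on stable leaves.

\begin{lem}\label{lem;pairs}
Let $\tau_0$ be the normalized restriction of $\tau$ to a $T$ invariant set of positive measure. There is $\delta>0$ such that every set $K$ with $\tau_0(K)>1-\delta$ contains two points $(\omega,y)$ and $(\omega,v(c)y)$ with $c\ne0$.
\end{lem}

\begin{proof}
We replace $\eta_\omega$ by its restriction to the invariant set, which does not decrease $h$. We may take $K$ compact. For $0<s\le s_0\le1/4$ put
\[
\cB^s=\cB(\tfrac14,s_0,s),\qquad\widetilde\cB^s=\cB(\tfrac18,s_0,s)=a\cB^{s/2}a^{-1}.
\]
Let $\cB'$ be either $\cB^{s/2}$ or $\widetilde\cB^s$. Taking products or inverses of such boxes multiplies their three radii by bounded factors. By comparing Haar measures, $(\cB^s)^{-1}$ is covered by $N=N(n)$ sets $O$ with $OO^{-1}\subset\cB'$.

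If $y\in Oy'$, then $Oy'\subset\cB'y$. So $\int_{Oy'}\eta_\omega(\cB'y)^{-1}\dd\eta_\omega(y)\le1$. By Fubini's theorem, every Borel set $V\subset Z$, with fibres $V_\omega$, satisfies
\begin{equation}\label{eq;cover}
\int\frac{\eta_\omega(\cB^sy\cap V_\omega)}{\eta_\omega(\cB'y)}\dd\tau_0(\omega,y)\le N\tau_0(V).
\end{equation}
In particular the nonnegative functions
\[
\Phi_s=\log\frac{\eta_\omega(\cB^sy)}{\eta_\omega(\cB^{s/2}y)},\qquad
\widetilde\Phi_s=\log\frac{\eta_\omega(\cB^sy)}{\eta_\omega(\widetilde\cB^sy)}
\]
are integrable. Their difference is a coboundary for $T$, so they have the same integral.

Suppose $K$ contains no pair as in the statement. By compactness we can choose $s_0$ so small that $\cB^sy\cap K_\omega\subset\widetilde\cB^sy$ for all $(\omega,y)\in K$ and all $s\le s_0$. Then \eqref{eq;cover} with $V=Z\setminus K$ gives $\int_K\widetilde\Phi_s\dd\tau_0\le N\delta$. With $V=Z$ and Jensen's inequality, it gives $\int_{Z\setminus K}\widetilde\Phi_s\dd\tau_0\le\delta\log(N/\delta)$ for small $\delta$.

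Sum $\Phi_s$ over $s=2^{-j}s_0$ with $0\le j<J$, divide by $J$, and apply Fatou's lemma. Since $\cB^{2^{-J}s_0}\subset\cB_J$, we obtain
\[
\int h\dd\tau_0\le N\delta+\delta\log(N/\delta).
\]
By Lemma \ref{lem;limit} this is false for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm;main}]
Let $E$ act on $Z$ by $\zeta\cdot(\omega,y)=(\zeta\cdot\omega,u(B\zeta)y)$. For $i\ge0$ and $z=(\omega,y)$, let $\tau_{i,z}$ be the law of the random point
\[
2^i(\xi'-\xi_{-i})\cdot z,\qquad\text{where $\xi'$ has law $\theta_{T^{-i}\omega}$.}
\]
By the first part of Lemma \ref{lem;limit}, the law of $\xi_0$ given $(-\xi_0)\cdot z$ is $\theta_\omega$. By $T$ invariance, the $\tau_{i,z}$ are therefore the conditional measures of $\tau$ for a decreasing sequence of $\sigma$-algebras. The atoms are the grid cubes of side $2^i$ in $E$ orbits.

By the reverse martingale theorem, the projections of $\tau_{i,z}$ to $X$ converge almost surely to a probability measure $f(z)$, and $\int f\dd\tau=\nu$. Wherever the limit exists, $f$ is constant on each atom, $f(Tz)=af(z)$, and
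\begin{equation}\label{eq;comm}
f(\omega,\gamma y)=\gamma f(\omega,y)\quad\text{for every $\gamma\in G$ commuting with $u(BE)$.}
\end{equation}
Let $Z_0$ be the set of $z$ for which $f(z)$ exists and is invariant under no element of $\mathcal U$. It is $T$ invariant and is a union of atoms. We claim that $\tau(Z_0)=0$.

Suppose not, and let $\tau_0$ be the normalized restriction of $\tau$ to $Z_0$. Choose a compact set $K\subset Z_0$ on which $f$ is continuous, and a set $\Omega_1$ as in Lemma \ref{lem;poly}. Put
\begin{align*}
K_1&=\{z\in K\cap(\Omega_1\times X):\tau_{i,z}(K)>3/4\text{ for all }i\ge0\},\\
K_2&=\{z:\#\{0\le i<J:T^iz\notin K_1\}\le J/100\text{ for all }J\ge1\}\subset K_1 .
\end{align*}
By the maximal inequalities for martingales and for $T$, we can make $\tau_0(K_2)$ as close to $1$ as we wish. So Lemma \ref{lem;pairs} gives points $z=(\omega,y)$ and $z'=(\omega,v(c)y)$ in $K_2$ with $c\ne0$.

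We choose pairs of integers $0\le j\le i$ with $i\to\infty$, such that $T^j\omega\in\Omega_1$ and $T^iz,T^iz'\in K_1$. If $cB=0$ we take $j=0$, and if $cB\ne0$ we take $i=2j$. Both choices are possible by the definition of $K_2$.

Let $\xi'$ have law $\theta_{T^j\omega}$, and put $\zeta=2^{i-j}(\xi'-\xi_j)$ and $\beta=B(\xi'-\xi_j)$. With probability greater than $1/2$, both $\zeta\cdot T^iz$ and $\zeta\cdot T^iz'$ lie in $K$. By Lemma \ref{lem;poly}(1), there is $\rho'>0$ independent of $i$ such that, with probability at least $3/4$,
\[
\|\beta\|\ge\rho'\ \text{ if }cB=0,\qquad|c\beta|\ge\rho'\ \text{ if }cB\ne0 .
\]
Fix $\xi'$ with both properties, and write $\zeta\cdot T^iz=(\omega_i,x_i)$. Then $\zeta\cdot T^iz'=(\omega_i,\gamma_ix_i)$, where
\[
\gamma_i=u(B\zeta)v(2^{-i}c)u(-B\zeta)=I+\begin{pmatrix}2^{-j}\beta c&-2^{i-2j}(c\beta)\beta\\2^{-i}c&-2^{-j}c\beta\end{pmatrix}.
\]
Along a subsequence $(\omega_i,x_i)\to(\omega_*,x_*)\in K$ and $\beta\to\beta_*\in BE$. Then $\gamma_i\to\gamma$, where
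\[
\gamma=\operatorname{diag}(I+\beta_*c,1)\ \text{ if }cB=0,\qquad\gamma=u(-(c\beta_*)\beta_*)\ \text{ if }cB\ne0 .
\]
In both cases $\gamma$ belongs to $\mathcal U$ and commutes with $u(BE)$, and $(\omega_*,\gamma x_*)\in K$.

The points $T^iz$ and $T^iz'$ lie in $K$, and their distance tends to $0$. So the distance between $f(\omega_i,x_i)=f(T^iz)$ and $f(\omega_i,\gamma_ix_i)=f(T^iz')$ tends to $0$. By continuity on $K$ and \eqref{eq;comm},
\[
f(\omega_*,x_*)=f(\omega_*,\gamma x_*)=\gamma f(\omega_*,x_*).
\]
This contradicts $K\subset Z_0$, and the claim is proved.

Thus for almost every $z$, the measure $f(z)$ is invariant under some $\gamma\in\mathcal U$. For $j\ge0$, the element $\gamma$ is a power of $a^{-j}\gamma a^j$, so it also preserves $f(T^{-j}z)=a^{-j}f(z)$. By the ergodic theorem, the averages $\frac1J\sum_{0\le j<J}f(T^{-j}z)$ converge almost surely to a probability measure $\bar f(z)$, and $\int\bar f\dd\tau=\nu$. The measure $\bar f(z)$ is invariant under $a$ and $\gamma$, so it equals $m_X$ by Lemma \ref{lem;unique}. Hence $\nu=m_X$. Together with Lemma \ref{lem;tight}, this proves the theorem.
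\end{proof}

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor;dioph}]
We pass from dimension to entropy as in \cite[\S9]{ekl}. After taking a subsequence, we may assume that $(A_k,h_k)\to\infty$. Let $\Delta_k=\Z^d\times h_k\Z$, and let $w_\xi$ be the image of $u(\xi)$ in $\hX$. Then
\[
\pi_{\Delta_k}(w_\xi)=a_{-\log_2h_k}\,u(h_k\xi)\Z^n .
\]
Suppose the corollary fails. Then there are $c,s>0$ such that the set $\Xi$ where the left side of \eqref{eq;dioph} exceeds $c$ has dimension greater than $s$. By Mahler's criterion there is a compact set $Y$, depending only on $c$, such that for every $\xi\in\Xi$ and every $k$ we have $a_tb_{A_k}\pi_{\Delta_k}(w_\xi)\in Y$ for all large $t$. The sets
\[
W_N=\{w\in\hX:a_tb_{A_k}\pi_{\Delta_k}(w)\in Y\text{ for all }t\ge0,\ k\le N\}
\]
are compact, forward invariant and decreasing.

Fix $N$. There are $t\in\N$ and a set $\Xi'\subset\Xi$ of dimension greater than $s$, and of diameter as small as we like, such that $a_tw_\xi\in W_N$ for $\xi\in\Xi'$. For large $j$, the set $\Xi'$ contains $2^{sj}$ points at mutual distance at least $2^{-j}$. Since $a$ expands $U$ by the factor $2$, the corresponding orbits in $\pr(W_N)$ separate by a fixed distance within time $j+O(1)$. So $a$ has topological entropy at least $s\log2$ on $\pr(W_N)$.

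By the variational principle and averaging over $S$, the set $\pr(W_N)$ carries an $S$ invariant probability measure of entropy at least $s/2$. Entropy is upper semicontinuous on invariant measures supported in a fixed compact subset of $X$ \cite[\S9]{ekl}. So $\bigcap_N\pr(W_N)=\pr(\bigcap_NW_N)$ carries an ergodic measure of positive entropy. Lift it to an $S$ ergodic measure $\mu$ on $\bigcap_NW_N$. All the measures $\nu_k$ are then supported on $Y$, contrary to Theorem \ref{thm;main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor;inv}]
The element $b_A$ acts ergodically on the space of $S$ ergodic components of such a measure and preserves their entropy. So almost every component $\mu$ has positive entropy. By Poincar\'e recurrence, almost every $\mu$ satisfies $b_{A^{k_i}}\mu\to\mu$ for some $k_i\to\infty$. This sequence is tight and $A^{k_i}\to\infty$, so $\mu=m_X$ by Theorem \ref{thm;real}.
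\end{proof}

\end{document}
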